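\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{claim}{Claim}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\J{{\mathcal J}}
\def\U{{\mathcal U}}
\def\F{{\mathcal R}}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\df}{def}

\begin{document}
\title{Continuity of pressure for complex maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F35; Secondary 37F10, 37F46, 37D35, 37C40}

\begin{abstract}
\noindent We study the pressure $P(f,t)$ of $-t\log|Df|$, $t\ge0$, as
$f$ ranges over all rational maps of a given degree. We prove that
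$\max\{P,0\}$ is continuous, and that where $P>0$ the pressure and the
equilibrium state are locally H\"older in $(f,t)$, also across the
bifurcation locus. We deduce that a limit of maps with invariant
densities has an invariant density, and that the hyperbolic dimensions
converge, provided the entropies stay away from zero.
\end{abstract}

\maketitle

\section{Introduction}

Once a measure or a numerical invariant has been attached to a
dynamical system, one wants to know how it responds to perturbation.
Our systems are the rational maps of degree $d\ge2$, which form a space
$\Rat_d$ with metric $\|f-\tilde f\|:=\sup_x\dist(f(x),\tilde f(x))$.
The invariant is the \emph{geometric pressure}
\[
P(f,t):=\sup_\mu\big(h_\mu-t\lambda(\mu)\big),\qquad
\lambda(\mu):=\int\log|Df|\,d\mu,\qquad t\ge0,
\]
where $\mu$ runs over the invariant probability measures on the Julia
set $\J(f)$. A measure attaining the supremum is an \emph{equilibrium
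state}.

Since $\lambda(\mu)\ge0$ by \cite{Prz}, the convex function
$t\mapsto P(f,t)$ is non-increasing. Its first zero
$\delta_*(f)\in(0,2]$ is the hyperbolic dimension of $\J(f)$. It is also
the least $\delta$ for which there is a \emph{$\delta$-conformal
measure}, that is, a probability $m$ on $\J(f)$ with
$m(f(A))=\int_A|Df|^\delta dm$ for all Borel sets $A$ on which $f$ is
injective; see \cite{PU}. By an \emph{acip} we mean an invariant
probability which is absolutely continuous with respect to a conformal
measure.

The dependence of $P$ on $f$ is well understood for hyperbolic maps
\cite{Ru}. For $t=0$, the equilibrium state and its exponent are
continuous \cite{Ma}, even H\"older \cite{DS}, on all of $\Rat_d$. For
$t>0$, approximation by hyperbolic sets \cite{PRS} makes $P$ lower
semicontinuous. The difficulty is the upper bound: $\log|Df|$ is
singular, so free energy may be lost in a weak limit, see
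\cite{PrzICM}. Moreover $\delta_*$ is known to be very discontinuous.
It jumps at $z^2+\frac14$ \cite{DSZ}, and on the boundary of the
Mandelbrot set it equals $2$ generically \cite{Sh} while being less than
$2$ on a dense set. Continuity of $\delta_*$ has been proved along
special sequences, with geometrically finite \cite{Mc} or
semi-hyperbolic \cite{R1} limits, or under uniform summability
\cite{GS}.

For interval maps with non-positive Schwarzian derivative, Dobbs and Todd
\cite{DT} proved general continuity theorems for positive pressure and
for equilibrium states. In $\Rat_d$ the Julia set itself can jump, and
no Markov structure near the critical points is known in general. To our
knowledge the continuity problem on $\Rat_d$ has been open for every
$t>0$. The following theorem, proved in Section~\ref{sec:pert}, solves
it.

\begin{theorem}\label{thm:pressure}
For every $\eps>0$ the function $\max\{P,\eps\}$ is locally H\"older
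continuous on $\Rat_d\times[0,\infty)$. Consequently $\max\{P,0\}$ is
continuous.
\end{theorem}

Nothing is assumed about critical orbits, indifferent cycles or rotation
domains. The truncation at $0$ is exactly what is needed: at a map $f$ in
the bifurcation locus, $P(\cdot,t)$ is continuous if and only if
$P(f,t)\ge0$, see Corollary~\ref{cor:sharp}.

For probability measures, let $\dist(\mu,\mu')$ be the supremum of
$\int\phi\,d\mu-\int\phi\,d\mu'$ over $1$-Lipschitz functions $\phi$.
This distance induces the weak topology. When $0\le t<\delta_*(f)$ we
write $\mu_{f,t}$ for the unique equilibrium state. Uniqueness is due to
Dobbs \cite{D1}, and existence for a large class of maps to Przytycki and
Rivera-Letelier \cite{PR2}. As we need estimates which are uniform in
$f$, we construct $\mu_{f,t}$ directly in Section~\ref{sec:eq}.

\begin{theorem}\label{thm:stable}
On the open set $\{(f,t):0\le t<\delta_*(f)\}$, the measure $\mu_{f,t}$,
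its entropy and its Lyapunov exponent are locally H\"older functions of
$(f,t)$.
\end{theorem}

At $t=\delta_*(f)$ the question becomes one about invariant densities. A
map has at most one ergodic acip of positive entropy (see
Theorem~\ref{thm:LD}). Let $H(f)$ be its entropy, and put $H(f)=0$ if
there is none.

\begin{theorem}\label{thm:acip}
For every $h>0$ the set $\{f\in\Rat_d:H(f)\ge h\}$ is closed, and the
restriction of $\delta_*$ to it is continuous. Moreover, every
$f\in\Rat_d$ satisfies
\begin{equation}\label{eq:H}
H(f)=\lim_{t\uparrow\delta_*(f)}\frac{P(f,t)}{1-t/\delta_*(f)}.
\end{equation}
\end{theorem}

Our setup resembles that of Bruin and Todd \cite{BT}. They take a
first return map with Koebe space and return time $\tau$, and observe
that by Kac's Lemma an acip forces $\sum\tau(W)m(W)<\infty$, the sum
being over the return domains. They then find polynomials for which this
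\emph{Kac sum} diverges. We attach such a sum to every map near a given
one, and prove that its tail is uniformly exponentially small, apart
from a family of returns which is too small to carry much entropy.
Positive pressure then allows us to discard all long returns, and the
short ones survive perturbation. Positive entropy bounds the Kac sum, and
so produces an acip.

Several ideas are borrowed. The return domain is built by the
method of Rivera-Letelier \cite{R2} and Dobbs \cite{D1,D2}.
Lemma~\ref{lem:count} elaborates the count of bad pull-backs in
\cite{PR1}. For interval maps, the control of return times by entropy and
the link between acips and a corner in the pressure appear in
\cite{IT,DT}. Inequalities of the form \eqref{eq:sqrt} are known for
Markov shifts \cite{Ka,RS}.

Section~\ref{sec:prelims} collects facts about inverse branches. In
Section~\ref{sec:kac} we construct the first return map and prove the
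main estimate. Section~\ref{sec:eq} turns this into information on
equilibrium states. Theorems~\ref{thm:pressure} and~\ref{thm:stable} are
proved in Section~\ref{sec:pert}, and Theorem~\ref{thm:acip} in
Section~\ref{sec:acip}. The appendices contain a counting lemma and an
approximation lemma.

We always work near a fixed map $f_0\in\Rat_d$. Constants $C$, and the
constants implied by the comparability sign $\approx$, may depend on
$f_0$ and on choices made for $f_0$, but not on $t$ or on the nearby map.

\section{Preliminaries}\label{sec:prelims}

We use the spherical metric, scaled so that the sphere has diameter $1$.
Let $\U_0$ be a small neighbourhood of $f_0$ and let $\Gamma\ge2$ bound
$|Df|$ for all $f\in\U_0$. Then $0\le\lambda(\mu)\le\log\Gamma$, so $P$
is uniformly Lipschitz in $t$. Since $P(f,t)\le0$ for $t\ge2$, we take
$t\in[0,2]$ from now on.

A \emph{branch} of $f$ of \emph{length} $|g|=n\ge0$ on a disc $B$ is a
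holomorphic map $g$ with $f^n\circ g=\mathrm{id}_B$. It is univalent, and
$g(B)$ is a component of $f^{-n}(B)$. So two branches of equal length on
$B$ coincide as soon as their images meet. The branches $f^k\circ g$,
$0\le k\le n$, are the \emph{truncations} of $g$. Note that
$|Dg|\ge\Gamma^{-|g|}$.

\begin{lemma}[Koebe Distortion Lemma]\label{lem:koebe}
There are $R_0\in(0,1)$ and $K\ge10$ such that, if $f\in\U_0$,
$\rho\le R_0$ and $g$ is a branch on $B=B(x,\rho)$, then for
$y,y'\in B(x,\rho/2)$,
\[
|Dg(y)|\le\frac{K\diam g(B)}{\rho}\le\frac K\rho,\qquad
\left|\log\frac{|Dg(y)|}{|Dg(y')|}\right|\le\frac{K\dist(y,y')}{\rho}.
\]
\end{lemma}

\begin{proof}
Take two repelling cycles of $f_0$ of period at least two. They persist,
and if $\U_0$ and $R_0$ are small then $B$ misses one of them. So $g$
omits that cycle. After rescaling $B$ and composing with a M\"obius map
from a compact family, $g$ is a univalent map from the unit disc to
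$\C\sm\{0\}$. Koebe's theorems bound $g''/g'$ and $g'/g$ on the disc of
radius $\frac12$, which gives the distortion bound. The other bound
follows on comparing the area of $g(B(x,\rho/2))$ with $(\diam g(B))^2$.
\end{proof}

Branches persist in the following sense. Let $g$ be a branch of $f$ of
length $n$ on $B(x,\rho)$, let $\tilde f\in\U_0$ and put
$\Delta=\|f-\tilde f\|$. Then $\tilde f^n\circ g$ is within
$\Delta\Gamma^n$ of the identity. If $\Delta\Gamma^n$ is small compared
with $\rho$, then by Cauchy's estimates and Rouch\'e's Theorem this map
has an inverse $\iota$ on $B(x,\rho/2)$ which is within
$C(\rho)\Delta\Gamma^n$ of the identity in $C^1$. We call
$\tilde g:=g\circ\iota$ the \emph{continuation} of $g$. It is a branch of
$\tilde f$ of length $n$.

\section{Uniform control of return times}\label{sec:kac}

\subsection{The first return map}

Given $z\in\J(f_0)$ and $R\le R_0$, put
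\[
r:=\frac R{2K},\qquad D:=B(z,R),\qquad D':=B(z,3r).
\]
A branch $g$ of $f$ on $D$ with $|g|\ge1$ is \emph{admissible} if every
truncation $w$ of positive length for which $w(D)$ meets $B(z,4r)$ has
$\diam w(D)<r$. We will use two rules.
\begin{itemize}
\item[(A1)] Truncations of positive length of an admissible branch are
admissible. If $g,u$ are admissible and $u(D)\subset D$, then $g\circ u$
is admissible.
\item[(A2)] If $u$ is admissible, $h$ is any branch on $B(x,\rho)$ with
$\rho\le R_0$, and $u(D)\subset B(x,\frac{r\rho}{4K})$, then $h\circ u$
is admissible.
\end{itemize}
The first is immediate. The second holds because, by
Lemma~\ref{lem:koebe}, every truncation of $h$ maps $u(D)$ to a set of
diameter at most $r/2$.

\begin{lemma}\label{lem:entry}
We can choose $z$ and $R$ with the following property. For each open set
$U$ meeting $\J(f_0)$, every $f$ close enough to $f_0$ has an admissible
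branch with image in $U$, whose length does not depend on $f$.
\end{lemma}

\begin{proof}
Let $p$ be a repelling periodic point of $f_0$ outside the forward orbits
of the critical points, and let $z\in\J(f_0)$ be a non-periodic point in a
linearising neighbourhood of $p$. The backward orbit of $z$ along the
cycle of $p$ stays a positive distance from $z$. So for small $R$, the
branches $w_k$, $k\ge1$, along this orbit are defined on $B(z,2R)$, their
images miss $B(z,2R)$, and a subsequence of these images shrinks to $p$.

Some iterated preimage of $p$ lies in $U$. Let $h$ be the corresponding
branch near $p$. For a suitable large $k$, the image of $h\circ w_k$ is
compactly contained in $U$, and the image of each truncation of positive
length either misses $B(z,2R)$ or has diameter less than $r/2$. Its
continuation is the required branch.
\end{proof}

Fix $z$ and $R$ from now on. Shrink $\U_0$ so that each $f\in\U_0$ has
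two admissible branches of bounded length with disjoint images in
$B(z,r)$. For $f\in\U_0$ let $Y=Y_f$ be the component containing $z$ of
\[
B(z,r)\cup\bigcup_{g\text{ admissible}}g(D').
\]
An admissible $g$ is a \emph{return} if $g(D')$ meets $Y$, in which case
$g(D')\subset Y$. It is a \emph{first return} if it is not a composition
of two returns. Let $\F=\F_f$ be the set of first returns.

\begin{lemma}\label{lem:nice}
For $f\in\U_0$:
\begin{itemize}
\item[(a)] $Y\subset B(z,2r)$;
\item[(b)] every return $g$ has $g(D)\subset D'$ and $|Dg|\le\frac12$ on
$B(z,R/2)$, and compositions of returns are returns;
\item[(c)] the sets $g(Y)$, $g\in\F$, are pairwise disjoint, and every
return is a composition of first returns in exactly one way.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_n$ be the union of the sets $g(D')$ with $g$ admissible and
$|g|\le n$. For (a) it suffices to show that each component $X$ of $A_n$
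meeting $D'$ has diameter less than $r$. We use induction, starting with
$A_0=\emptyset$. Among the branches whose images make up $X$, let $g$
have the least length $k$. Then $f^k(X)$ is a connected subset of
$D'\cup A_{n-k}$ containing $D'$, so it lies in $B(z,4r)\subset D$ by
induction. Hence $X$ lies in the component $g(D)$ of $f^{-k}(D)$. As
$g(D)$ meets $D'$, its diameter is less than $r$.

Part (b) follows from (a), (A1) and Lemma~\ref{lem:koebe}. For (c), let
$g,h\in\F$ with $|g|\le|h|$ and $g(a)=h(b)$ for some $a,b\in Y$. If
$|g|<|h|$, then $w=f^{|g|}\circ h$ is admissible and $w(b)=a$. So $w$ is a
return and $h=g\circ w$, which is impossible. Thus $|g|=|h|$ and $g=h$. It
follows that the value of a return at $z$ determines its outermost
factor, and uniqueness follows by induction.
\end{proof}

The set $\F$ has at least two elements, and at most $d^n$ of length $n$.
Let $\sigma$ be the shift on the space $\Sigma$ of sequences
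$\omega=(\omega_0,\omega_1,\dots)$ in $\F$. We write $[g]$ for the
cylinder $\{\omega_0=g\}$, and put $\dist(\omega,\omega')=2^{-k}$ if the
first disagreement is at index $k$. Define
\[
\pi(\omega):=\lim_{k\to\infty}\omega_0\circ\dots\circ\omega_k(z),\quad
\tau(\omega):=|\omega_0|,\quad
\Lambda(\omega):=-\log|D\omega_0(\pi(\sigma\omega))|.
\]
Then $\pi$ is $4r$-Lipschitz and $0<\Lambda\le\tau\log\Gamma$. Since
$\pi(\omega)\in\omega_0(Y)$, the map $\pi$ is injective. Its values are
limits of repelling periodic points, so they lie in $\J(f)$.

If $\nu$ is a $\sigma$-invariant probability with finite Kac sum
$\int\tau\,d\nu$, its \emph{spread} is the $f$-invariant probability
\[
\mu:=\frac1{\int\tau\,d\nu}\sum_{k\ge0}(f^k\circ\pi)_*
\big(\nu|_{\{\tau>k\}}\big).
\]
It is the image of the invariant measure on the tower over $\nu$ under a
map which is injective on each level $[g]\times\{k\}$. Countable-to-one
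factor maps preserve entropy, so the formulas of Abramov and Kac give
\begin{equation}\label{eq:kac}
h_\mu=\frac{h_\nu}{\int\tau\,d\nu},\qquad
\lambda(\mu)=\frac{\int\Lambda\,d\nu}{\int\tau\,d\nu};
\end{equation}
compare \cite{Zw}. The next lemma is proved in Appendix B.

\begin{lemma}\label{lem:approx}
Let $f\in\U_0$ and let $\mu$ be ergodic with $h_\mu>0$. There are spreads
$\mu_k$, each of a measure using finitely many symbols, such that
$\mu_k\to\mu$, $\lambda(\mu_k)\to\lambda(\mu)$ and
$\liminf h_{\mu_k}\ge h_\mu$.
\end{lemma}

\subsection{The tail of the Kac sum}

The \emph{weight} of a return is
\[
W(g)=W_{f,t}(g):=|Dg(z)|^t\,e^{-|g|P(f,t)}.
\]
It plays the part of the conformal measure of the domain $g(Y)$. All three
theorems rest on the following proposition.

\begin{proposition}\label{prop:tail}
For every $\eps>0$ there are a neighbourhood $\U\subset\U_0$ of $f_0$ and
$C,\kappa>0$ such that for each $f\in\U$ there is a partition
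$\F=\F'\cup\F''$ with
\[
\#\{g\in\F':|g|=n\}\le Ce^{\eps n},\qquad
\sum_{g\in\F'',\,|g|=n}W(g)\le Ce^{-\kappa n}
\]
for all $n\ge1$ and all $t\in[0,2]$.
\end{proposition}

We need two lemmas. The first bounds the total weight of the domains of
the $k$-th return.

\begin{lemma}\label{lem:mass}
For $f\in\U_0$, $t\in[0,2]$ and $k\ge1$,
\[
\sum_{g_1,\dots,g_k\in\F}W(g_1\circ\dots\circ g_k)\le e^{2K}.
\]
\end{lemma}

\begin{proof}
Let $S_n$ be the sum of $|Dg(z)|^t$ over all returns of length $n$. These
returns have disjoint images, so they generate a horseshoe for $f^n$. Give
it the Bernoulli measure with probabilities $|Dg(z)|^t/S_n$, and average
along $f$. By Lemma~\ref{lem:koebe}, the resulting measure shows that
$nP(f,t)\ge\log S_n-2K$.

For $s>0$ let $a_k(s)$ be the sum in the statement with $W(g)$ replaced by
$W(g)e^{-s|g|}$. By the above and Lemma~\ref{lem:nice}(c),
$\sum_ka_k(s)<\infty$. On the other hand
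$W(g\circ h)\ge e^{-2K}W(g)W(h)$, so $a_{kl}(s)\ge(e^{-2K}a_k(s))^l$ for
all $l$. Therefore $a_k(s)\le e^{2K}$, and we let $s\to0$.
\end{proof}

Fix $n_0$ with $f_0^{n_0}(B(z,r))\supset\J(f_0)$, and let $E$ be the
finite set of critical values of $f_0^{n_0}$. Suppose we are given a
compact set $Z\subset\J(f_0)\sm E$ and $\rho,\eta>0$. For an orbit
$x_0,\dots,x_n$ of $f$, we call a time $1\le j\le n$ \emph{good} if
$\dist(x_j,Z)<\eta$ and there is a branch of length $j$ on $B(x_j,\rho)$
sending $x_j$ to $x_0$. The second lemma, proved in Appendix A, says that
orbits with few good times are rare.

\begin{lemma}\label{lem:count}
For every $\eps>0$ there are $Z$, $\rho$ and $\theta>0$ with the following
property. For every $\eta>0$ there is $C$ such that, for all $f$ close
enough to $f_0$ and all $n$, at most $Ce^{\eps n}$ orbits
$x_0,\dots,x_n=z$ have fewer than $\theta n$ good times.
\end{lemma}

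\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Take $Z,\rho,\theta$ from Lemma~\ref{lem:count}. Decreasing $\rho$ only
creates more good times. Since $Z$ is compact and misses $E$, we may
therefore assume that $\rho\le R/2$ and that, for $f$ near $f_0$, every
disc $B(x,\rho)$ with $\dist(x,Z)<\rho$ carries a branch of length $n_0$
with image in $B(z,r)$. Put
\[
\eta_1:=\frac{r\rho}{4K},\qquad \eta:=\frac{\eta_1\rho}{3K}.
\]
Let $Z_0$ consist of $z$ and a finite $\eta$-dense subset of $Z$. For
$a\in Z_0$, Lemma~\ref{lem:entry} gives an admissible $u_a$ of bounded
length with $u_a(D)\subset B(a,\eta)$. Let $\U$ be a neighbourhood of
$f_0$ in which all this and Lemma~\ref{lem:count} apply.

To $g\in\F$ of length $n$ we associate the orbit $x_j=f^j(g(z))$,
$0\le j\le n$, which determines $g$. Put $g$ in $\F'$ if this orbit has
fewer than $\theta n$ good times, and in $\F''$ otherwise. The bound for
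$\F'$ is Lemma~\ref{lem:count}.

Call $j$ a \emph{stop} of $g$ if $j$ is good or $j\in\{0,n\}$. Stops have
three properties.
\begin{itemize}
\item For each stop $j$ there is a branch $\gamma_j$ of length $j$ on
$B(x_j,\rho)$ with $\gamma_j(x_j)=x_0$.
\item For each stop $j>0$ we can choose $a\in Z_0$ with
$\dist(a,x_j)<2\eta$.
\item For each stop $i<n$ there is a branch $v$ of bounded length on
$B(x_i,\rho)$ with image in $B(z,r)$. For $i=0$ this is because
$B(x_0,\rho)\subset D$.
\end{itemize}
Given stops $i<j$, let $h=f^i\circ\gamma_j$, so that $h(x_j)=x_i$. We call
the pair $(a,h|_{B(a,\rho/2)})$ a \emph{segment}, and give it the weight
$|Dh(a)|^te^{-|h|P(f,t)}$. A segment may arise from many first returns, but
it is counted only once below.

\begin{claim}
The sum of the weights of all segments is at most a constant $A\ge1$.
\end{claim}

\begin{proof}
For each segment fix $g,i,j$ which produce it. Let $U=B(x_j,3\eta)$ and
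$h_k=f^{k-i}\circ h$ for $i\le k\le j$. Lemma~\ref{lem:koebe} gives
$h_k(U)\subset B(x_k,\eta_1)$. Since $u_a(D)\subset U$, two applications of
(A2) show that
\[
\hat h:=v\circ h\circ u_a
\]
is admissible. Its image lies in $B(z,r)$, so it is a return. Its weight is
comparable to that of the segment, and $\hat h$, $a$ and $|v|$ together
determine the segment. By Lemma~\ref{lem:mass}, it is now enough to bound
the number $q$ of factors in the decomposition
$\hat h=g_1\circ\dots\circ g_q$ into first returns.

Put $k_l=i-|v|+|g_1|+\dots+|g_l|$. All but a bounded number of the $k_l$
lie strictly between $i$ and $j$. Fix $M$ with $2^{-M}<\eta_1$. If $q$
exceeds a certain constant, there is $l>M$ with
\[
i<k_{l-M}<k_{l+1}<j.
\]
We show that $g$ then splits at time $k:=k_l$, which is a contradiction.

Write $k'=k_{l+1}$ and $y=u_a(z)$. The points $h_k(y)$ and $h_{k'}(y)$ are
images of $z$ under returns, so they lie in $Y$. As $2\eta_1<r$, both
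$h_k(U)$ and $h_{k'}(U)$ lie in $D'$. Let
$w=f^{|v|}\circ g_1\circ\dots\circ g_l$, an admissible branch of length
$k-i$. Comparing lengths and values at $y$, we find
\[
h_k=g_{l+1}\circ h_{k'}\quad\text{and}\quad h=w\circ h_k\quad\text{on }U.
\]
Evaluating at $x_j$ gives $x_k\in g_{l+1}(D')\subset Y$ and $w(x_k)=x_i$.
In particular $f^k\circ g$ is a return.

Next, $w$ is the composition of a branch on $D$ with the $M$ returns
$g_{l-M+1},\dots,g_l$. Hence
\[
\diam w(D)\le\frac KR\,2^{1-M}r=2^{-M}<\eta_1,
\]
so $w(D)\subset B(x_i,\eta_1)$ and $\gamma_i\circ w$ is admissible by (A2).
It sends $x_k\in Y$ to $x_0\in Y$, so it is a return as well. Thus
$g=(\gamma_i\circ w)\circ(f^k\circ g)$ is not a first return.
\end{proof}

Each $g\in\F''$ of length $n$ has at least $N:=\lceil\theta n\rceil-1$
stops strictly between $0$ and $n$. Any choice of $k$ of them cuts $g$ into
a sequence of $k+1$ segments. By Lemma~\ref{lem:koebe}, the product of
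their weights is at least $e^{-2K(k+1)}W(g)$. The sequence determines the
chosen stops through the lengths of its terms, and it determines $g(z)$ if
we apply the segments to $z$ in turn. So with $A'=e^{2K}A$,
\[
\binom Nk\sum_{g\in\F'',\,|g|=n}W(g)\le(A')^{k+1}.
\]
Take $k=\lfloor N/(2A')\rfloor$. Then $\binom Nk\ge(2A')^k$, and the sum is
at most $A'2^{-k}$, which is exponentially small in $n$.
\end{proof}

\section{Equilibrium states}\label{sec:eq}

In this section and the next, fix $\eps>0$ and the corresponding $\U$, and
assume that
\begin{equation}\label{eq:positive}
f\in\U\quad\text{and}\quad P(f,t)\ge2\eps.
\end{equation}
Then $W(g)\le e^{-2\eps|g|}$. Taking $\kappa\le\eps$, we get from
Proposition~\ref{prop:tail}
\begin{equation}\label{eq:exptail}
\sum_{g\in\F,\,|g|=n}W(g)\le Ce^{-\kappa n}.
\end{equation}
The \emph{defect} of an invariant probability $\mu$ on $\J(f)$ is
$\df(\mu):=P(f,t)-h_\mu+t\lambda(\mu)\ge0$.

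\begin{proposition}\label{prop:eq}
Assume \eqref{eq:positive}. There is a $\sigma$-invariant probability
$\nu_{f,t}$ whose spread $\mu_{f,t}$ is an equilibrium state, and
$\nu_{f,t}[g]\approx W(g)$ with constants independent of $\eps$. Moreover,
every invariant probability $\mu$ on $\J(f)$ satisfies
\begin{equation}\label{eq:sqrt}
\dist(\mu,\mu_{f,t})+|\lambda(\mu)-\lambda(\mu_{f,t})|\le C\sqrt{\df(\mu)}.
\end{equation}
\end{proposition}

We use the Ruelle--Perron--Frobenius Theorem for the full shift on
countably many symbols, see \cite[Chapter 2]{MU}, and \cite{KKM} for the
uniformity of the constants. The norm $\|\cdot\|_{\rm Lip}$ includes the
supremum norm.

\begin{theorem}\label{thm:RPF}
Let $\Phi:\Sigma\to\R$ satisfy
$|\Phi(g\omega)-\Phi(g\omega')|\le4\dist(\omega,\omega')$ and
$\sum_g\sup_{[g]}e^\Phi<\infty$, and let $\Pi$ be its pressure. There is a
function $b$ with $\|b\|_{\rm Lip}\le C_0$ such that the numbers
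\[
p(g|\omega):=\exp\big(\Phi(g\omega)+b(g\omega)-b(\omega)-\Pi\big)
\]
sum to $1$ for each $\omega$. There is an invariant probability $\nu$ for
which they are the conditional probabilities of the first symbol given the
others. The operator $L\psi(\omega):=\sum_gp(g|\omega)\psi(g\omega)$
satisfies
$\|L^k\psi-\int\psi\,d\nu\|_\infty\le C_0\beta^k\|\psi\|_{\rm Lip}$. Here
$C_0$ and $\beta<1$ are absolute constants.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:eq}]
By Lemma~\ref{lem:koebe} and \eqref{eq:exptail}, Theorem~\ref{thm:RPF}
applies to $\Phi=-t\Lambda-P(f,t)\tau$. Lemma~\ref{lem:mass} gives
$\Pi\le0$.

Let $\nu'$ be invariant with $\int\tau\,d\nu'<\infty$. Let $\mu'$ be its
spread and $q(g|\omega)$ its conditional probabilities. The partition into
cylinders $[g]$ is a generator of finite entropy, so by \eqref{eq:kac},
\begin{equation}\label{eq:relent}
0\le\int\sum_gq\log\frac qp\,d\nu'
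=\Pi-h_{\nu'}-\int\Phi\,d\nu'=\Pi+\df(\mu')\int\tau\,d\nu'.
\end{equation}
Also, by Jensen's inequality and \eqref{eq:exptail},
\[
\Big(\frac\kappa2-\df(\mu')\Big)\int\tau\,d\nu'
=h_{\nu'}+\int\Big(\Phi+\frac{\kappa\tau}2\Big)d\nu'
\le\log\sum_g\sup_{[g]}e^{\Phi+\kappa\tau/2}\le C.
\]
So the Kac sums are bounded when $\df(\mu')\le\kappa/4$. Since $P(f,t)>0$,
the pressure is a supremum over ergodic measures of positive entropy. By
Lemma~\ref{lem:approx} there are spreads with arbitrarily small defect, and
\eqref{eq:relent} forces $\Pi=0$. Hence $\nu_{f,t}:=\nu$ satisfies
$\nu[g]\approx W(g)$, with constants depending only on $K$. Its Kac sum is
finite, and \eqref{eq:relent} with $\nu'=\nu$ shows that its spread
$\mu_{f,t}$ has defect zero.

To prove \eqref{eq:sqrt}, let $\phi$ be either a $1$-Lipschitz function or
$\log|Df|$. Put $\bar\phi=\int\phi\,d\mu_{f,t}$ and
\[
\psi(\omega)=\sum_{0\le k<\tau(\omega)}
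\big(\phi(f^k(\pi\omega))-\bar\phi\big).
\]
Then $\int\psi\,d\nu=0$ and $|\psi|\le C\tau$. Lemma~\ref{lem:koebe},
applied to the truncations of $g$, gives
$|\psi(g\omega)-\psi(g\omega')|\le C|g|\dist(\omega,\omega')$. So
$\|L\psi\|_{\rm Lip}\le C$ by \eqref{eq:exptail}, and
$\xi:=\sum_{k\ge1}L^k\psi$ is uniformly bounded. The function
$\psi^*:=\psi+\xi-\xi\circ\sigma$ has $L\psi^*=0$ and $|\psi^*|\le C\tau$.
Using $e^x\le1+x+x^2e^{|x|}$ and \eqref{eq:exptail}, we find a uniform
$s_0>0$ with
\[
L(e^{s\psi^*})\le1+Cs^2\quad\text{for }|s|\le s_0.
\]
For $\nu'$ as above, Jensen's inequality and \eqref{eq:relent} now give
\[
s\int\psi\,d\nu'=s\int\psi^*d\nu'
\le\df(\mu')\int\tau\,d\nu'+Cs^2.
\]
Divide by $\int\tau\,d\nu'\ge1$ and take
$s=\pm\min\{s_0,\sqrt{\df(\mu')}\}$, or let $s\to0$ from both sides if the
defect vanishes. As defects are uniformly bounded, we obtain
$|\int\phi\,d\mu'-\bar\phi|\le C\sqrt{\df(\mu')}$.

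So \eqref{eq:sqrt} holds for spreads, and by Lemma~\ref{lem:approx} for
ergodic measures of positive entropy. It is trivial for measures of zero
entropy, whose defect is at least $2\eps$. The general case follows by
ergodic decomposition and concavity of the square root.
\end{proof}

\section{Perturbing the map}\label{sec:pert}

We now prove Theorems~\ref{thm:pressure} and~\ref{thm:stable}, by carrying
most of $\mu_{f,t}$ over to a nearby map.

Let $g_*$ be a shortest first return; its length is uniformly bounded. For
$N\ge|g_*|$ let $\Sigma_N\subset\Sigma$ be the full shift on the finitely
many symbols of length at most $N$. Let $\omega\mapsto\omega^N$ replace
every longer symbol by $g_*$, and let $\nu^N$ be the image of an invariant
measure $\nu$ with finite Kac sum. The entropy lost under this map is at
most the entropy lost by the partition into first symbols, so
\begin{equation}\label{eq:loss}
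0\le h_\nu-h_{\nu^N}\le\sum_{|g|>N}\nu[g]\,(1-\log\nu[g]).
\end{equation}
We estimate such sums by the elementary inequality
\begin{equation}\label{eq:young}
-x\log x\le ax+e^{-a}\qquad(x\ge0,\ a\in\R).
\end{equation}

\begin{proposition}\label{prop:transport}
There are $C,\alpha>0$ with the following property. Assume
\eqref{eq:positive}, let $\tilde f\in\U_0$ and put $\Delta=\|f-\tilde f\|$.
Then $\tilde f$ has an invariant probability $\tilde\mu$ on $\J(\tilde f)$
with
\begin{gather*}
h_{\tilde\mu}-t\lambda(\tilde\mu)\ge P(f,t)-C\Delta^\alpha,\\
\dist(\tilde\mu,\mu_{f,t})+|\lambda(\tilde\mu)-\lambda(\mu_{f,t})|
\le C\Delta^\alpha.
\end{gather*}
\end{proposition}

\begin{proof}
We may assume that $\Delta$ is small and positive. Let $N$ be the largest
integer with $\Delta\le\Gamma^{-4N}$, and write $\nu=\nu_{f,t}$.

First we discard the long returns. By \eqref{eq:exptail}, \eqref{eq:loss}
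and \eqref{eq:young} with $a=|g|\log(2d)$, we have
$h_{\nu^N}\ge h_\nu-Ce^{-\kappa N/2}$. Moreover
\[
|\Phi(\omega)-\Phi(\omega^N)|\le C\tau(\omega)1_{\{\tau>N\}}(\omega)
+C\sum_{k\ge1}2^{-k}1_{\{\tau>N\}}(\sigma^k\omega),
\]
and the integral of the right hand side is at most $Ce^{-\kappa N/2}$. So
the spread $\mu^N$ of $\nu^N$ has defect at most $Ce^{-\kappa N/2}$, which
is bounded by a constant times a positive power of $\Delta$. By
\eqref{eq:sqrt}, $\mu^N$ satisfies both inequalities of the proposition.

Next we move the short returns. Each $g\in\F$ with $|g|\le N$ has a
continuation $\tilde g$, and by Lemma~\ref{lem:koebe},
\[
\dist(\tilde g,g)+\big|\log|D\tilde g|-\log|Dg|\big|\le C\Delta\Gamma^N
\quad\text{on }B(z,R/4).
\]
So the maps $\tilde g$ contract $B(z,R/4)$ into $B(z,4r)$. They define a
coding map $\tilde\pi:\Sigma_N\to\J(\tilde f)$ with
$\tilde f^\tau\circ\tilde\pi=\tilde\pi\circ\sigma$ and
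$\dist(\tilde\pi,\pi)\le C\Delta\Gamma^N\le C\Gamma^{-3N}$.

We check that $\tilde\pi$ is injective. For $\omega\in\Sigma_N$, the disc
$B(\pi\omega,r\Gamma^{-N})$ is mapped by $f^{\tau(\omega)}$ into $D'$, so it
lies in $\omega_0(D')\subset Y$. Applying this to $\sigma\omega$ and pulling
back once more, we get $B(\pi\omega,r\Gamma^{-2N})\subset\omega_0(Y)$. By
Lemma~\ref{lem:nice}(c), if $\omega_0\ne\omega'_0$ then
$\dist(\pi\omega,\pi\omega')\ge r\Gamma^{-2N}$, and so
$\tilde\pi\omega\ne\tilde\pi\omega'$ when $N$ is large. Since each
$\tilde g$ is injective, so is $\tilde\pi$.

Let $\tilde\mu$ be the spread of $\nu^N$ formed with $\tilde f$ and
$\tilde\pi$. Formula \eqref{eq:kac} applies to it too. So
$h_{\tilde\mu}=h_{\mu^N}$ and
$|\lambda(\tilde\mu)-\lambda(\mu^N)|\le C\Delta\Gamma^N\le C\Delta^{1/2}$.
For $k<N$ the points $\tilde f^k(\tilde\pi\omega)$ and $f^k(\pi\omega)$ are
within $C\Delta\Gamma^{2N}\le C\Delta^{1/2}$ of each other, so
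$\dist(\tilde\mu,\mu^N)\le C\Delta^{1/2}$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
For $f,\tilde f\in\U$ and all $t\ge0$ we have
\[
\max\{P(f,t),2\eps\}\le\max\{P(\tilde f,t),2\eps\}
+C\|f-\tilde f\|^\alpha.
\]
This is trivial if $P(f,t)<2\eps$, and follows from
Proposition~\ref{prop:transport} otherwise. We may exchange $f$ and
$\tilde f$, and $P$ is uniformly Lipschitz in $t$. So $\max\{P,2\eps\}$ is
H\"older on $\U\times[0,\infty)$. As $f_0$ and $\eps$ were arbitrary, the
first assertion follows. The function $\max\{P,0\}$ is the uniform limit of
$\max\{P,\eps\}$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $P(f_0,t_0)=3\eps>0$. By Theorem~\ref{thm:pressure}, condition
\eqref{eq:positive} holds near $(f_0,t_0)$. Take $(f,t)$ and
$(\tilde f,\tilde t)$ there, and let $\tilde\mu$ be given by
Proposition~\ref{prop:transport}. Its defect with respect to
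$(\tilde f,\tilde t)$ is at most $C(\Delta^\alpha+|t-\tilde t|)$. Applying
\eqref{eq:sqrt} at $(\tilde f,\tilde t)$ gives
\[
\dist(\mu_{f,t},\mu_{\tilde f,\tilde t})
+|\lambda(\mu_{f,t})-\lambda(\mu_{\tilde f,\tilde t})|
\le C(\Delta^\alpha+|t-\tilde t|)^{1/2}.
\]
The entropy of $\mu_{f,t}$ equals $P(f,t)+t\lambda(\mu_{f,t})$, so it is
H\"older too.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $t\ge0$ and let $f_0$ lie in the bifurcation locus of $\Rat_d$. Then
$P(\cdot,t)$ is continuous at $f_0$ if and only if $P(f_0,t)\ge0$.
\end{corollary}

\begin{proof}
Since $P(f,0)=\log d$, let $t>0$. By \cite{PRS}, $P(f,t)$ is the supremum of
the pressures on hyperbolic subsets of $\J(f)$. These persist, so
$P(\cdot,t)$ is lower semicontinuous. If $P(f_0,t)\ge0$, it is upper
semicontinuous at $f_0$ by Theorem~\ref{thm:pressure}. Conversely, by
\cite{MSS}, $f_0$ is a limit of maps with a parabolic cycle. The measure on
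such a cycle shows that $P\ge0$ for those maps.
\end{proof}

If $f$ is a polynomial with connected Julia set, the integral means spectrum
of its basin of infinity is $\beta_f(t)=t-1+P(f,t)/\log d$, see
\cite{BMS,PR2}. The measure of maximal entropy gives
$P(f,t)\ge(1-t)\log d$, so Theorem~\ref{thm:pressure} has the following
consequence.

\begin{corollary}
For polynomials of degree $d$ with connected Julia set, $\beta_f(t)$ is
continuous in $(f,t)$ for $0\le t\le1$, and locally H\"older for $0\le t<1$.
\end{corollary}

\section{Invariant densities}\label{sec:acip}

At $t=\delta_*(f)$ the returns in $\F'$ are no longer negligible, and they
can make the Kac sum diverge. We show that they can do so only at the cost
of the entropy. Acips are recognised by the following result of Ledrappier
\cite{Le} and Dobbs \cite{D1}.

\begin{theorem}\label{thm:LD}
Let $m$ be a $\delta$-conformal measure and let $\mu$ be ergodic with
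$\lambda(\mu)>0$. Then $\mu\ll m$ if and only if $h_\mu=\delta\lambda(\mu)$.
In that case $\mu$ is the only such measure, it is equivalent to $m$, and it
is generated by an expanding induced Markov map with Koebe space.
\end{theorem}

In this situation $\delta=\delta_*(f)$, because
$h_\mu\le\delta_*\lambda(\mu)$ and $\delta_*$ is the least conformal
exponent. Recall also that $h_\mu>0$ implies $\lambda(\mu)>0$, by Ruelle's
inequality.

\begin{proof}[Proof of Theorem~\ref{thm:acip}]
We begin with \eqref{eq:H}. Take $f_0=f$ and write $\delta=\delta_*(f)$. By
convexity, $P(f,t)/(1-t/\delta)$ decreases to a limit $h_0\ge0$ as
$t\uparrow\delta$. If $H(f)>0$, then testing the pressure against the acip
gives
\begin{equation}\label{eq:line}
P(f,t)\ge H(f)(1-t/\delta).
\end{equation}
So $H(f)\le h_0$, and for the converse we may assume $h_0>0$.

For $t<\delta$ let $\nu_t$ and $\mu_t$ be given by
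Proposition~\ref{prop:eq}. Since $h_{\mu_t}\le\delta\lambda(\mu_t)$, we have
$P(f,t)\le h_{\mu_t}(1-t/\delta)$, and so $h_{\mu_t}\ge h_0$. Recall that
$\nu_t[g]\le CW_{f,t}(g)$ with $C$ independent of $t<\delta$.

Now take any $\eps>0$ and the partition of Proposition~\ref{prop:tail}.
Apply \eqref{eq:young} with $a=2\eps|g|$ on $\F'$ and with $a=|g|\log(2d)$
on $\F''$. For $N\ge0$ this gives
\begin{equation}\label{eq:enttail}
-\sum_{|g|>N}\nu_t[g]\log\nu_t[g]\le2\eps\int\tau\,d\nu_t+c_N(\eps),
\end{equation}
where $c_N(\eps)=C\sum_{n>N}(e^{-\eps n}+ne^{-\kappa n}+2^{-n})$ is
independent of $t$ and tends to $0$ as $N\to\infty$. With $N=0$ and
$\eps=h_0/4$, formula \eqref{eq:kac} yields
\[
h_0\int\tau\,d\nu_t\le h_{\nu_t}\le\frac{h_0}2\int\tau\,d\nu_t+c_0(h_0/4).
\]
So the Kac sums of the measures $\nu_t$ are bounded.

As there are finitely many symbols of each length, the family $(\nu_t)$ is
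tight. Choose $t_k\uparrow\delta$ such that $\nu_{t_k}$ converges weakly to
an invariant probability $\nu$, and $\int\tau\,d\nu_{t_k}\to T<\infty$. The
functions $\tau$ and $\Lambda$ are continuous and positive, so
\[
\int\tau\,d\nu\le T,\qquad
\int\Lambda\,d\nu\le\liminf_k\int\Lambda\,d\nu_{t_k}.
\]
Entropy is upper semicontinuous on $\Sigma_N$, so \eqref{eq:loss} and
\eqref{eq:enttail} give
\[
\limsup_kh_{\nu_{t_k}}\le h_{\nu^N}+\frac TN+2\eps T+c_N(\eps).
\]
Letting $N\to\infty$ and then $\eps\to0$, we get
$\limsup_kh_{\nu_{t_k}}\le h_\nu$. But $h_{\nu_t}\ge h_0\int\tau\,d\nu_t$,
and $h_{\nu_t}\ge t\int\Lambda\,d\nu_t$ because $P(f,t)>0$. Hence the spread
$\mu$ of $\nu$ has $h_\mu\ge h_0$ and $h_\mu\ge\delta\lambda(\mu)$. Since
$P(f,\delta)=0$, almost every ergodic component $\mu'$ of $\mu$ has
$h_{\mu'}=\delta\lambda(\mu')$, and one of these has entropy at least $h_0$.
It is an acip by Theorem~\ref{thm:LD}. This proves \eqref{eq:H}.

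Finally let $f_k\to f$ with $H(f_k)\ge h>0$. Pass to any subsequence along
which $\delta_*(f_k)$ has a limit $\delta'$. The set $\{P>0\}$ is open, so
$\delta'\ge\delta_*(f)$. For $t<\delta'$, inequality \eqref{eq:line} for
$f_k$ and Theorem~\ref{thm:pressure} give
\[
\max\{P(f,t),0\}\ge h(1-t/\delta')>0.
\]
Therefore $\delta_*(f)=\delta'$, and $H(f)\ge h$ by \eqref{eq:H}.
\end{proof}

\begin{corollary}
For each $h>0$, the maps which preserve an ergodic probability of entropy at
least $h$, absolutely continuous with respect to area, form a closed subset
of $\Rat_d$.
\end{corollary}

\begin{proof}
For such a map, normalised area on the Julia set is $2$-conformal, so
$\delta_*=2$ and $H\ge h$. By Theorem~\ref{thm:acip}, a limit map has an
ergodic acip of entropy at least $h$ with respect to a $2$-conformal measure
$m$. The induced map of Theorem~\ref{thm:LD} and Lemma~\ref{lem:koebe} give
$\liminf_{s\to0}m(B(x,s))/s^2<\infty$ for $m$-almost every $x$. So $m$ is
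absolutely continuous with respect to area.
\end{proof}

\begin{remark}
The Fibonacci-like, Feigenbaum and long-branched polynomials shown in
\cite{BT} to have no acip of full support satisfy $H(f)=0$. So their pressure
has left derivative zero at $\delta_*$, and $H(f_k)\to0$ along every sequence
$f_k\to f$, even if each $f_k$ is hyperbolic.
\end{remark}

\section*{Appendix A}

Here we count the orbits with few good times. Care is needed because an
orbit of $f$ may pass through the Fatou set of $f_0$ and come back.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $F$ be the finite set formed by $f_0^{-1}(E)$ and the critical points of
$f_0$. Let $V_0$ be a small open neighbourhood of the attracting cycles of
$f_0$ with $f_0(\overline{V_0})\subset V_0$ and $z\notin V_0$. For $f$ near
$f_0$ we have $f(V_0)\subset V_0$, so orbits ending at $z$ avoid $V_0$.

Let $L$ be a large integer, to be fixed at the end in terms of $\eps$, $d$
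and $\#F$, and put $\theta=1/L$. Choose $s>0$ so that the following hold for
$f$ near $f_0$, where periodicity refers to $f_0$:
\begin{itemize}
\item if $a\in F$ is not periodic, then visits of an $f$-orbit to $B(a,s)$
are more than $L$ iterates apart;
\item if $a\in F$ is periodic and critical, then $B(a,s)\subset V_0$;
\item $f$ is injective on the union $V_1$ of the discs $B(a,s)$ over the
remaining $a\in F$.
\end{itemize}
The last is possible because $f_0$ is injective on its periodic points.
Choose $s'>0$ with $f^{-1}(B(E,s'))\subset B(F,s)$ for $f$ near $f_0$, and
put $Z=\J(f_0)\sm B(E,s'/2)$. Choose $\rho$ so that, for $k\le L$, all
components of the preimage under $f_0^k$ of a disc of radius $2\rho$ have
diameter less than $s/2$. The same then holds for $f$ near $f_0$ and discs of
radius $\rho$. We also require each critical point of $f$ to be within $s/2$
of one of $f_0$.

Now let $\eta$ be given; we may assume $\eta<s'/2$. The set
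\[
Q_0:=\{y:\dist(f_0(y),\J(f_0))\ge\eta/2\}
\]
is a compact subset of the Fatou set of $f_0$. Let $O$ be the union of the
Siegel discs and Herman rings of $f_0$, on which $f_0$ is injective. Take an
open $V_2\supset Q_0\cap O$ with compact closure in $O$. For $f$ near $f_0$,
the map $f$ is injective on $V_2$ and $\|f-f_0\|<\eta/2$.

By the classification of periodic Fatou components, the compact set
$Q:=Q_0\sm(V_0\cup V_2)$ contains no recurrent point of $f_0$. So it is null
for every $f_0$-invariant probability. It follows that there is $n_1$ such
that, for $f$ near $f_0$, each orbit segment of length $n_1$ visits $Q$ at
most $n_1/L$ times. Indeed, otherwise a limit of empirical measures, for
longer and longer segments of maps tending to $f_0$, would give $Q$ mass at
least $1/L$.

Consider an orbit $x_0,\dots,x_n=z$. Call $i$ \emph{marked} if $x_i\in Q$, or
if $x_i$ is within $s$ of a non-periodic point of $F$. There are at most
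$(\#F+1)n/L+C$ marked times. We reconstruct the orbit backwards from time
$n$. At time $j\ge1$ we make one of three moves.

\begin{itemize}
\item[(a)] If $j$ is good, move to $j-1$. There are at most $d$ choices.

\item[(b)] Suppose that $\dist(x_j,Z)<\eta$ but $j$ is not good. There is a
least $k\le j$ such that the component of $f^{-k}(B(x_j,\rho))$ containing
$x_{j-k}$ contains a critical point of $f$. Move to $j-k$. By minimality,
$f^k$ has degree at most $d$ on this component. Given $x_j$ and $k$, there are
at most $2d-2$ such components, and so at most $2d^2$ choices for $x_{j-k}$.
If $k\le L$, then $x_{j-k}$ is within $s$ of a critical point of $f_0$. That
point is not periodic, since $x_{j-k}\notin V_0$, so $j-k$ is marked.

\item[(c)] If $\dist(x_j,Z)\ge\eta$, move to $j-1$. If $j-1$ is marked, we
allow all $d$ choices. If not, the move is \emph{forced}: $x_j$ determines
$x_{j-1}$. Indeed, if $\dist(x_j,E)<s'$, then $x_{j-1}$ is the unique preimage
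of $x_j$ in $V_1$. Otherwise $\dist(x_j,\J(f_0))\ge\eta$, so $x_{j-1}\in Q_0$,
and $x_{j-1}$ is the unique preimage of $x_j$ in $V_2$.
\end{itemize}

Every unforced move starts at a good time, or ends at a marked time, or is
longer than $L$. So an orbit with fewer than $\theta n$ good times needs at
most $n':=(\#F+3)n/L+C$ unforced moves. It is determined by their starting
times, their ending times and the choices made. The number of these orbits is
therefore at most
\[
\sum_{i\le n'}\binom ni^2(2d^2)^i.
\]
This is at most $Ce^{\eps n}$ once $(\#F+3)/L$ is small enough in terms of
$\eps$ and $d$.
\end{proof}

\section*{Appendix B}

In this appendix $f\in\U_0$ is fixed and no uniformity is needed. We use
Katok's approximation theorem in the form of \cite[Theorem 11.6.1]{PU}: if
$\mu$ is ergodic with $\lambda(\mu)>0$ and $\zeta>0$, then there is a
topologically transitive expanding repeller $X\subset\J(f)$ with
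$h_{\rm top}(f|_X)>h_\mu-\zeta$, such that every invariant probability $\mu'$
on $X$ has $\dist(\mu',\mu)<\zeta$ and $|\lambda(\mu')-\lambda(\mu)|<\zeta$.

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
First, every open set $U$ meeting $\J(f)$ contains the image of an admissible
branch. Indeed, $\pi(\Sigma)$ is uncountable, so it contains a point $y_0$
outside the forward orbits of the critical points. Some branch near $y_0$ has
image in $U$. There are returns whose images are arbitrarily small
neighbourhoods of $y_0$, and (A2) applies.

Take $0<\zeta<h_\mu/2$ and $X$ as above. Along all sufficiently long orbit
segments in $X$, the empirical measure is within $2\zeta$ of $\mu$, and the
average of $\log|Df|$ is within $2\zeta$ of $\lambda(\mu)$. As $X$ is
uncountable, it contains a point $x$ outside the forward orbits of the
critical points. Since $Y$ meets $\J(f)$, there is a branch $v$ on a small
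disc $B(x,\rho')$ with image in $Y$. Put $\eta'=r\rho'/(8K)$.

The number of preimages of $x$ under $(f|_X)^n$ grows at the exponential rate
$h_{\rm top}(f|_X)$, and finitely many forward images of $X\cap B(x,\eta')$
cover $X$. So for infinitely many $n$ there are at least
$e^{n(h_\mu-2\zeta)}$ points $y\in X\cap B(x,\eta')$ with $f^n(y)=x$. As $X$ is
expanding, the corresponding branches $h_y$ are all defined on one disc
$B(x,\rho'')$, with $\rho''\le R_0$ independent of $n$.

Choose an admissible $u$ whose image lies in a very small disc about $x$,
independently of $n$. By Lemma~\ref{lem:koebe} we can arrange that
$f^k\circ h_y\circ u(D)$ stays within $\min\{\eta',\zeta\}$ of $f^k(y)$ for
$0\le k\le n$, and that (A2) applies twice. The maps $v\circ h_y\circ u$ are
then distinct returns of the same length $n+|u|+|v|$.

Take the uniform Bernoulli measure on the horseshoe which they generate, and
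let $\mu'$ be its average along $f$. For large $n$,
\[
h_{\mu'}\ge h_\mu-3\zeta,\qquad\dist(\mu',\mu)\le4\zeta,\qquad
|\lambda(\mu')-\lambda(\mu)|\le3\zeta,
\]
the last by the distortion bound in Lemma~\ref{lem:koebe}. Finally, write each
of these returns as a word in $\F$. Concatenating independent, uniformly
chosen words, and averaging over the positions in the first word, gives a
$\sigma$-invariant measure on finitely many symbols whose spread is $\mu'$.
Letting $\zeta\to0$ completes the proof.
\end{proof}

\end{document}
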